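\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\T{\mathsf{T}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\eps{\varepsilon}
\def\Diag{\mathrm{Diag}}
\def\diag{\mathrm{diag}}
\def\PosSLP{\mathrm{PosSLP}}

\begin{document}

\title{Spectral operators of matrices: uniform semismoothness and the exact complexity of strongly convex matrix optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spectral operators of matrices inherit semismoothness from the vector mappings that generate them [C. Ding, D.F. Sun, J. Sun, and K.C. Toh, SIAM J. Optim. {\bf 30}, 630--659 (2020)]. This gives quadratic convergence of Newton's method, but only in a neighborhood that depends on the eigenvalues of the unknown solution. We prove a global semismoothness estimate that is free of this dependence. As a consequence, a strongly convex quadratic plus a polyhedral convex spectral function can be minimized to accuracy $\eps$ with a number of arithmetic operations that is polynomial in the dimension, the logarithm of the condition number, and $\log\log(1/\eps)$. No strict complementarity or eigenvalue gap is assumed. The result covers semidefinite least squares, least squares with a nuclear norm penalty, and the nearest correlation matrix problem. For rational data, exact questions about the solution can therefore be decided in polynomial time in the unit-cost arithmetic model. We also prove a matching hardness result: exact semidefinite least squares is polynomial-time equivalent to $\PosSLP$.
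\end{abstract}

\section{Introduction}

A spectral operator keeps the eigenvectors of a symmetric matrix and transforms its eigenvalues by a permutation-equivariant mapping. Ding, Sun, Sun and Toh \cite{DSST18,DSST20} developed the calculus of these operators as a foundation for Newton methods in matrix optimization problems (MOPs). A basic MOP is
\begin{equation}\label{eq:mop}
\min_{X\in\S^n}\ \tfrac12\langle X,\cM X\rangle+\langle C,X\rangle+f(\lambda(X)),
\end{equation}
where $\cM$ is a positive definite linear operator and $f$ is a symmetric polyhedral convex function. When $f$ is the indicator of $\R^n_+$, this is the semidefinite least squares problem, that is, the projection onto the positive semidefinite (PSD) cone in an arbitrary Euclidean metric. Other choices of $f$ give the nuclear, spectral and Ky Fan norms. The nearest correlation matrix problem \cite{Higham02,Malick04,QiSun06} is a close relative.

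The proximal mapping of $f\circ\lambda$ is strongly semismooth; see \cite{SS02} for the PSD cone and \cite{DSST20} in general. The semismooth Newton method \cite{QS93} is therefore locally quadratically convergent, and this fact underlies several successful solvers \cite{QiSun06,ZST10,LST18}. However, it gives no bound on running time. For the PSD cone, the radius of quadratic convergence is controlled by the smallest nonzero eigenvalue of the solution and of its multiplier. This number is unknown in advance and can be arbitrarily small, even if $\cM$ is well conditioned. For rational data, the general separation bounds allow it to be doubly exponentially small. Recent work weakens the nonsingularity assumptions \cite{FDL24}, but the fast rate remains asymptotic. The global bounds for interior-point methods \cite{NN94} and smoothing Newton methods \cite{DDLZ26} are proportional to $\log(1/\eps)$.

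The difference between $\log(1/\eps)$ and $\log\log(1/\eps)$ is what separates approximate from exact computation. Questions such as the rank of the solution may require accuracy $2^{-2^{\mathrm{poly}}}$, and a linearly convergent method needs exponentially many steps to reach it. For polyhedral problems, algorithms whose operation count does not depend on the linear term go back to Tardos \cite{Tardos86}, Granot and Skorin-Kapov \cite{GS90}, and Vavasis and Ye \cite{VY96}. For linear programming, the dependence on the data has recently been removed altogether; see \cite{LP26} and its references. Much less is known over the PSD cone. Exact semidefinite programming (SDP) lies in $\mathrm{NP}\cap\mathrm{coNP}$ over the reals \cite{Ramana97} and in the counting hierarchy \cite{Meiburg26}, and it can be solved in exponential time \cite{PK97}. It is at least as hard as $\PosSLP$ \cite{TV08}, the problem of deciding whether an integer given by a straight-line program is positive \cite{ABKM09}. To our knowledge, no polynomial bound on the number of arithmetic operations was known even for exact semidefinite least squares.

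In this paper we determine the exact complexity of \eqref{eq:mop}. Our starting point is a uniform version of the semismoothness theorem of \cite{DSST20}. At every matrix, a polyhedral spectral operator has at most $n+1$ critical scales $p$, and the Newton remainder at any distance $\delta$ is at most a fixed constant times $\max_p\min\{p,\delta^2/p\}$ (Theorem \ref{thm:scales}). Newton's method is thus fast except near these few scales, wherever they lie. We draw three consequences.
\begin{itemize}
\item[(i)] The classical semismooth Newton method with Armijo line search reaches accuracy $\eps$ in $O(n\log\log(1/\eps))$ iterations, plus a term that depends on neither $\eps$ nor the spectrum of the solution (Theorem \ref{thm:damped}).
\item[(ii)] A safeguarded variant solves \eqref{eq:mop} with a number of arithmetic operations polynomial in $n$, the size of $f$, the logarithm of the condition number of $\cM$, and $\log\log((4+\|C\|)/\eps)$ (Theorem \ref{thm:main}). This is a Tardos-type theorem for the PSD cone.
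\item[(iii)] For rational data, the sign of any polynomial in the solution can be found in polynomial time with a $\PosSLP$ oracle (Theorem \ref{thm:exact}). Conversely, comparing one entry of the solution of a semidefinite least squares problem with $1/2$ is $\PosSLP$-hard (Theorem \ref{thm:hard}).
\end{itemize}
We do not settle the exact complexity of general SDP. Section \ref{sec:conc} explains where the argument stops.

Several ideas come from earlier work. Fast progress between finitely many scales is the principle behind layered interior-point methods \cite{VY96} and Renegar's treatment of clustered polynomial roots \cite{Renegar87}. The combination of quadratic convergence with separation bounds was used for probabilistic polynomial systems in \cite{ESY12}. The simulation of arithmetic on very small numbers in our hardness proof follows the strategy of \cite{EY10}.

Section \ref{sec:prelim} collects the facts that we need about spectral operators, and Section \ref{sec:uniform} proves the uniform estimate. Newton methods are analyzed in Section \ref{sec:newton}, and the exact complexity is determined in Section \ref{sec:exact}. Section \ref{sec:ext} treats correlation matrices, products of cones and rectangular matrices. Section \ref{sec:conc} concludes.

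We use the following notation.
\begin{itemize}
\item $\S^n$ is the space of real symmetric $n\times n$ matrices, with $n\ge2$. The vector $\lambda(X)$ lists the eigenvalues of $X$ in nonincreasing order, and $\Pi$ is the projection onto the PSD cone.
\item $\|\cdot\|$ is the Euclidean norm of a vector, the Frobenius norm of a matrix, or the induced norm of a linear operator. We write $\|\cdot\|_2$ for the spectral norm and $\|\cdot\|_1$ for the sum of the absolute values of the entries.
\item $\Diag(z)$ is the diagonal matrix with diagonal $z$, and $\diag(X)$ is the diagonal of $X$. The vector of ones is $\mathbf 1$.
\item $P_h(Z)=\mathrm{argmin}_X\{h(X)+\frac12\|X-Z\|^2\}$ is the proximal mapping of $h$.
\item An \emph{arithmetic operation} is $+,-,\times,\div$ or a comparison. Roots and rounding are not allowed. Logarithms have base $2$.
\end{itemize}

\section{Spectral operators of matrices}\label{sec:prelim}

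Throughout, $g:\R^n\to\R^n$ is nonexpansive and \emph{symmetric}, meaning that $g(Qz)=Qg(z)$ for every permutation matrix $Q$. Comparing $z$ with the vector obtained by exchanging $z_i$ and $z_j$ gives
\begin{equation}\label{eq:gij}
|g_i(z)-g_j(z)|\le|z_i-z_j|.
\end{equation}
The spectral operator of $g$ is defined by $G(U\Diag(z)U^\T)=U\Diag(g(z))U^\T$ for orthogonal $U$. It is well defined \cite{DSST18}, and $G(Z)$ commutes with $Z$. The argument of Hoffman and Wielandt \cite{HW53} gives its Lipschitz constant.

\begin{proposition}\label{prop:lip}
$G$ is nonexpansive.
\end{proposition}
\begin{proof}
Let $X=U_1\Diag(x)U_1^\T$, $Y=U_2\Diag(y)U_2^\T$ and $W=U_1^\T U_2$. Then
\begin{equation}\label{eq:HW}
(U_1^\T(X-Y)U_2)_{ij}=W_{ij}(x_i-y_j),\qquad (U_1^\T(G(X)-G(Y))U_2)_{ij}=W_{ij}(g_i(x)-g_j(y)).
\end{equation}
The matrix $(W_{ij}^2)$ is doubly stochastic, so it is a convex combination of permutation matrices $Q$. For each of them, $\|g(x)-Qg(y)\|^2\le\|x-Qy\|^2$. Averaging these inequalities proves the claim.
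\end{proof}

\begin{definition}\label{def:poly}
The mapping $g$ is \emph{polyhedral of size $\beta$} if $\R^n$ is a finite union of polyhedra with nonempty interior, called \emph{cells}, with the following properties.
\begin{itemize}
\item[(a)] Each cell is described by inequalities $\langle a,z\rangle\le b$ with integer data of absolute value at most $\beta$.
\item[(b)] On each cell $g$ is affine, with rational coefficients whose numerators and denominators are at most $\beta$ in absolute value.
\item[(c)] A given routine, with rational constants of the same size, returns for each $z$ the affine piece of a cell containing $z$. It uses a number of arithmetic operations polynomial in $n$ and $\log\beta$.
\end{itemize}
A closed proper convex permutation-invariant function $f$ is \emph{admissible of size $\beta$} if $P_f$ is polyhedral of size $\beta$.
\end{definition}

Examples are the indicators of $\R^n_+$, of the unit simplex and of $[0,1]^n$, the $\ell_1$ and $\ell_\infty$ norms, and the sum of the $k$ largest entries or absolute values. In each case $P_f$ is computed by sorting, and $\log\beta=O(\log n)$.

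Let $Z=U\Diag(z)U^\T$ with $z=\lambda(Z)$, and let $J\in\R^{n\times n}$ satisfy $\|J\|_2\le1$. Put
\[
A_{ij}=\frac{g_i(z)-g_j(z)}{z_i-z_j}\quad\text{if }z_i\ne z_j,\qquad A_{ij}=\frac{J_{ii}+J_{jj}}2\quad\text{otherwise}.
\]
Define a linear operator $V$ on $\S^n$ as follows, where $\widetilde H=U^\T HU$:
\begin{equation}\label{eq:V}
(U^\T(VH)U)_{ij}=A_{ij}\widetilde H_{ij}\quad(i\ne j),\qquad \diag(U^\T(VH)U)=J\,\diag(\widetilde H).
\end{equation}
By \eqref{eq:gij}, $\|V\|\le1$. If $g$ is polyhedral and $J$ is its linear part on a cell containing $z$, we call $V$ a \emph{Newton operator} at $Z$. Almost every $Z$ has distinct eigenvalues and has $z$ on the boundary of no cell. At such points $G$ is differentiable and $G'(Z)=V$ \cite[Theorem 7]{DSST18}.

We shall solve equations of the form
\begin{equation}\label{eq:F}
F(y):=\cD y+\cB\,G(\cA y+Z_0)+c=0,\qquad y\in\R^d,
\end{equation}
where $d\ge2$ and $\cA,\cB,\cD$ are linear operators of norm at most $1$. The mapping $F$ is $2$-Lipschitz.

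\begin{definition}\label{def:reg}
Let $\kappa\ge2$ and $R\ge\|Z_0\|$. Equation \eqref{eq:F} is \emph{$(\kappa,R)$-conditioned} if it has a solution $y^*$ with $\|y^*\|\le R$ such that, with $Z^*=\cA y^*+Z_0$,
\begin{itemize}
\item[(A1)] $\langle F(y),y-y^*\rangle\ge\|y-y^*\|^2/\kappa$ whenever $\|y-y^*\|\le3R$;
\item[(A2)] $\cD+\cB V\cA$ has an inverse of norm at most $\kappa$ for every Newton operator $V$ at every $Z$ with $\|Z-Z^*\|\le R/\kappa$.
\end{itemize}
\end{definition}

The optimality condition of \eqref{eq:mop} is
\begin{equation}\label{eq:GE}
0\in\cM X+C+\partial(f\circ\lambda)(X).
\end{equation}
We allow $\cM$ to be non-self-adjoint, so that strongly monotone semidefinite complementarity problems are included. We assume only that, for a given $K\ge1$,
\begin{equation}\label{eq:K}
\|\cM\|\le K,\qquad\langle H,\cM H\rangle\ge\|H\|^2/K\quad\forall\,H\in\S^n.
\end{equation}
The Peaceman--Rachford transformation \cite{LM79} puts \eqref{eq:GE} in the form \eqref{eq:F}.

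\begin{proposition}\label{prop:PR}
Let $f$ be admissible of size $\beta$ and let \eqref{eq:K} hold. Put $g=2P_f-\mathrm{id}$, $\cT=(I+\cM)^{-1}(I-\cM)$, and
\[
F(y)=y-\cT G\big(\tfrac12(y+y^\T)\big)+2(I+\cM)^{-1}C,\qquad y\in\R^{n\times n}.
\]
Then $g$ is polyhedral of size $3\beta$. The equation $F(y)=0$ is $(\kappa,R)$-conditioned with $\kappa=2K^3$ and $R=\kappa(1+\|g(0)\|_1+2\|C\|_1)$. The unique solution of \eqref{eq:GE} is $X^*=\frac12(Z^*+G(Z^*))$.
\end{proposition}
\begin{proof}
The reflection $g$ is nonexpansive, and $G=2P_{f\circ\lambda}-I$ by \cite{Lewis96}. The graph of $\partial(f\circ\lambda)$ consists of the pairs $\frac12(Z+G(Z),Z-G(Z))$ with $Z\in\S^n$. Substituting such a pair in \eqref{eq:GE} gives $F(Z)=0$. Every zero of $F$ is a symmetric matrix, so the two problems are equivalent. Next,
\[
\|(I-\cM)H\|^2=\|(I+\cM)H\|^2-4\langle H,\cM H\rangle\le\Big(1-\frac4{K(1+K)^2}\Big)\|(I+\cM)H\|^2 .
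\]
Hence $\|\cT\|\le1-1/\kappa$, and $I-F$ is a contraction with this constant. This gives existence and uniqueness of $y^*$, property (A1), and $\|y^*\|\le\kappa\|F(0)\|\le R$. Property (A2) follows from $\|V\|\le1$.
\end{proof}

\section{Uniform semismoothness}\label{sec:uniform}

For a finite set $\cS$ of positive numbers, define
\[
\rho_\cS(\delta)=\max_{p\in\cS}\min\{p,\delta^2/p\},\qquad\rho_\emptyset=0 .
\]
This function is nondecreasing and satisfies $\rho_\cS(2\delta)\le4\rho_\cS(\delta)$. Our first result compares the Newton remainder of $G$ with that of $g$. It holds for every symmetric nonexpansive $g$ and at every distance.

\begin{theorem}\label{thm:transfer}
Let $Z,\overline Z\in\S^n$ satisfy $\|Z-\overline Z\|\le\delta$ with $\delta>0$, and put $z=\lambda(Z)$ and $\bar z=\lambda(\overline Z)$. Let $V$ be given by \eqref{eq:V}, and let $\mathcal G$ be the set of nonzero gaps $|\bar z_i-\bar z_j|$. Then
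\[
\|G(Z)-G(\overline Z)-V(Z-\overline Z)\|\le\|g(z)-g(\bar z)-J(z-\bar z)\|+10n\,\rho_{\mathcal G}(\delta).
\]
\end{theorem}
\begin{proof}
We may take $Z=\Diag(z)$. Write
\[
H=Z-\overline Z,\quad\overline G=G(\overline Z),\quad\Delta=G(Z)-\overline G,\quad E=\Delta-VH,\quad\gamma=\rho_{\mathcal G}(\delta).
\]
We have $\|z-\bar z\|\le\delta$ and $\|\Delta\|\le\delta$. If $\gamma\ge\delta/4$, then $\|E\|\le2\delta\le8\gamma$ and we are done. So assume $\gamma<\delta/4$. By the definition of $\gamma$, each pair $(i,j)$ is either \emph{near}, with $|\bar z_i-\bar z_j|\le\gamma$, or \emph{far}, with $|\bar z_i-\bar z_j|\ge\delta^2/\gamma>4\delta$. If $\gamma=0$, all pairs are near.

(a) \emph{Far pairs.} Since $\overline G$ commutes with $Z-H$, we have the commutator identity
\[
[Z,\overline G]=[H,\overline G]=[H,G(Z)]-[H,\Delta].
\]
Its $(i,j)$ entry reads $(z_i-z_j)\overline G_{ij}=(g_j(z)-g_i(z))H_{ij}-[H,\Delta]_{ij}$. For a far pair, $|z_i-z_j|\ge\delta^2/(2\gamma)$, and therefore
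\[
E_{ij}=-\overline G_{ij}-A_{ij}H_{ij}=\frac{[H,\Delta]_{ij}}{z_i-z_j}.
\]
As $\|[H,\Delta]\|\le2\delta^2$, the far entries of $E$ have total Frobenius norm at most $4\gamma$.

(b) \emph{Near pairs, including $i=j$.} Write $\overline Z=W\Diag(\bar z)W^\T$ with $W$ orthogonal. Let $u$ be either $\bar z$ or $g(\bar z)$, and let $B=W\Diag(u)W^\T$. By \eqref{eq:gij} and the orthogonality of $W$,
\[
|B_{ij}-u_iI_{ij}|=\Big|\sum_k(u_k-u_i)W_{ik}W_{jk}\Big|\le\sum_k|\bar z_k-\bar z_i|\,|W_{ik}|\,|W_{jk}| .
\]
The indices $k$ near $i$ contribute at most $\gamma$. Let $k$ be far from $i$, and put $t=|\bar z_k-\bar z_i|$. Then $|z_i-\bar z_k|\ge3t/4$ and $|z_j-\bar z_k|\ge11t/16$. Since $(z_l-\bar z_k)W_{lk}=(HW)_{lk}$ for all $l$,
\[
t\,|W_{ik}|\,|W_{jk}|\le\frac2t\,|(HW)_{ik}|\,|(HW)_{jk}|\le\frac{2\gamma}{\delta^2}\,|(HW)_{ik}|\,|(HW)_{jk}| .
\]
By the Cauchy--Schwarz inequality, these terms sum to at most $2\gamma$. Thus, for every near pair,
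\begin{equation}\label{eq:near}
|\overline Z_{ij}-\bar z_iI_{ij}|\le3\gamma,\qquad|\overline G_{ij}-g_i(\bar z)I_{ij}|\le3\gamma .
\end{equation}
For a near pair with $i\ne j$, this gives $|E_{ij}|\le|\overline G_{ij}|+|\overline Z_{ij}|\le6\gamma$. On the diagonal,
\[
\diag E=\big[g(z)-g(\bar z)-J(z-\bar z)\big]+\big[g(\bar z)-\diag\overline G\big]+J\big[\diag\overline Z-\bar z\big],
\]
and by \eqref{eq:near} the last two terms together have norm at most $6\sqrt n\,\gamma$. Apart from the first bracket, the near entries therefore contribute at most $6n\gamma$. Adding the bound from (a) completes the proof.
\end{proof}

The last term in Theorem \ref{thm:transfer} has the right order for all $\delta$. To see this, take $g(z)=(|z_1|,|z_2|)$ and $\overline Z=\Diag(p,-p)$, and let $Z-\overline Z$ have zero diagonal and off-diagonal entries $\delta$. The remainder of $g$ vanishes. The remainder of $G$ equals $-p\,(1-p/\sqrt{p^2+\delta^2})I$, whose norm is of order $\min\{p,\delta^2/p\}$.

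A polyhedral mapping may have exponentially many cells. The next theorem shows that they produce only $n+1$ scales.

\begin{theorem}\label{thm:scales}
Let $g$ be polyhedral of size $\beta$. There is a number $\chi\ge1$, depending only on $n$ and $\beta$ and satisfying $\log\chi=O(n\log(n\beta))$, with the following property. For every $\overline Z\in\S^n$ there is a set $\cS$ of at most $n+1$ positive numbers such that
\begin{equation}\label{eq:uniform}
\|G(Z)-G(\overline Z)-V(Z-\overline Z)\|\le\chi\,\rho_\cS(\delta)
\end{equation}
for all $\delta>0$, all $Z$ with $\|Z-\overline Z\|\le\delta$, and all Newton operators $V$ at $Z$.
\end{theorem}
\begin{proof}
Put $\bar z=\lambda(\overline Z)$ and $\chi_0=(n+1)(n+1)!\,\beta^{n+1}$. For a nonzero $v=(a,b)\in\mathbb Z^{n+1}$ with $\|v\|_\infty\le\beta$, let $r(v)=|\langle a,\bar z\rangle-b|$. List these vectors in nondecreasing order of $r$, and select each vector that is not in the span of its predecessors. This gives $v_1,\dots,v_{n+1}$. Let $\cS$ consist of the nonzero numbers among $r(v_1),\dots,r(v_{n+1})$.

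Given $v$, let $v_k$ be the last selected vector that does not come after $v$. Then $v$ is a linear combination of $v_1,\dots,v_k$. By Cramer's rule, the coefficients are at most $k!\,\beta^k$ in absolute value. Hence $r(v_k)\le r(v)\le\chi_0r(v_k)$, and so
\begin{equation}\label{eq:rv}
\min\{r(v),\delta^2/r(v)\}\le\chi_0\,\rho_\cS(\delta)\qquad\text{whenever }r(v)>0 .
\end{equation}
Every nonzero gap of $\bar z$ has the form $r(v)$. Thus $\rho_{\mathcal G}\le\chi_0\rho_\cS$.

It remains to bound the remainder of $g$. Let $P$ be the cell that contains $z=\lambda(Z)$ and defines $J$, and let $x$ be the point of $P$ nearest to $\bar z$. Since $g(z)-g(x)=J(z-x)$,
\[
\|g(z)-g(\bar z)-J(z-\bar z)\|=\|g(x)-g(\bar z)-J(x-\bar z)\|\le2\|x-\bar z\| .
\]
Suppose that $x\ne\bar z$, and let $r>0$ be the largest violation by $\bar z$ of an inequality defining $P$. We use Hoffman's argument \cite{Hoffman52}. Write $\bar z-x=\sum_lt_la_l$, where $t_l\ge0$ and the $a_l$ are linearly independent normals of inequalities active at $x$. Cramer's rule gives $\sum_lt_l\le\chi_0\|\bar z-x\|$. Therefore
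\[
\|\bar z-x\|^2=\sum_lt_l(\langle a_l,\bar z\rangle-b_l)\le\chi_0r\|\bar z-x\| .
\]
Since $z\in P$ and $\|z-\bar z\|\le\delta$, we have $r\le n\beta\delta$, and hence $r\le(n\beta)^2\min\{r,\delta^2/r\}$. By \eqref{eq:rv}, $\|\bar z-x\|\le(n\beta\chi_0)^2\rho_\cS(\delta)$. Theorem \ref{thm:transfer} now gives \eqref{eq:uniform} with $\chi=2(n\beta\chi_0)^2+10n\chi_0$.
\end{proof}

\section{Global complexity of semismooth Newton methods}\label{sec:newton}

In this section $g$ is polyhedral of size $\beta$. We apply Theorem \ref{thm:scales} at $\overline Z=Z^*$ and write $\rho=\rho_\cS$. The set $\cS$ appears only in the analysis, and the algorithms do not need to know it.

Given $\Gamma\ge1$, we call $\delta>0$ \emph{regular} if it lies in none of the \emph{windows} $[p/(4\Gamma),4\Gamma p]$ with $p\in\cS$. For regular $\delta$ we have $\rho(\delta)\le\delta/(4\Gamma)$.

\begin{lemma}\label{lem:count}
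Let $R\ge\delta_0\ge\delta_1\ge\cdots$ and $0<\eps\le R$. Suppose that $\delta_{j+1}\le\max\{2\Gamma\rho(\delta_j),\eps\}$ whenever $\delta_j>\eps$ is regular. Then at most $(n+2)(1+\log\log(2R/\eps))$ of the terms $\delta_j>\eps$ are regular.
\end{lemma}
\begin{proof}
Let $a<b$ be adjacent elements of $\cS\cup\{0,\infty\}$. There are at most $n+2$ such pairs, and every regular number lies in one of the intervals $(4\Gamma a,b/(4\Gamma))$. On this interval, $\rho(\delta)=\max\{a,\delta^2/b\}$.

The terms that exceed $\eps$ and lie in the interval are consecutive, say $\delta_k,\dots,\delta_{k+m}$. Suppose that $m\ge1$. For $k\le j<k+m$ we have $\delta_{j+1}>\max\{2\Gamma a,\eps\}$. The hypothesis then forces $b<\infty$ and $\delta_{j+1}\le2\Gamma\delta_j^2/b$. The numbers $t_j=2\Gamma\delta_j/b$ thus satisfy $t_k\le1/2$ and $t_{j+1}\le t_j^2$. It follows that $\eps/R<t_{k+m}/t_k\le2^{1-2^m}$, so $m\le\log\log(2R/\eps)$.
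\end{proof}

\subsection{The damped Newton method}

Let $f$ be admissible of size $\beta$ and take $g=P_f$. Then $G=P_{f\circ\lambda}=\nabla\Theta$ for a convex function $\Theta$. Proximal augmented Lagrangian methods lead to subproblems of the form
\[
\min_y\ \theta(y):=\tfrac12\langle y,\cD y\rangle+\langle c,y\rangle+\Theta(\cA y+Z_0),\qquad I/\kappa\preceq\cD\preceq I,\quad\|\cA\|\le1 .
\]
Here $F=\nabla\theta$ has the form \eqref{eq:F} with $\cB=\cA^*$. The usual method computes $s=-M^{-1}F(y)$, where $M=\cD+\cA^*V\cA$ and $V$ is a Newton operator at $\cA y+Z_0$. It then moves to $y+\alpha s$, where $\alpha$ is the first of $1,\frac12,\frac14,\dots$ that satisfies $\theta(y+\alpha s)\le\theta(y)+\frac\alpha4\langle F(y),s\rangle$.

\begin{theorem}\label{thm:damped}
Let $\kappa\ge2$, $\|y^0-y^*\|\le R$ and $0<\eps\le R$. The damped Newton method started at $y^0$ is within $\eps$ of the minimizer $y^*$ after
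\[
O\big(n\log\log(4\kappa R/\eps)+\kappa^2n\log(\kappa\chi)\big)
\]
iterations. The implied constant is absolute.
\end{theorem}
\begin{proof}
The matrix $J$ is symmetric with $0\preceq J\preceq I$, and $0\le A_{ij}\le1$ by the monotonicity of $g$. Hence $I/\kappa\preceq M\preceq2I$. At an iterate $y\ne y^*$, put
\[
e=y-y^*,\qquad\Delta=\theta(y)-\theta(y^*),\qquad\delta=\sqrt{2\kappa\Delta}.
\]
The function $\theta$ is $1/\kappa$-strongly convex with a $2$-Lipschitz gradient. Thus $\|e\|\le\delta\le\sqrt{2\kappa}\,\|e\|$ and $\|F(y)\|^2\ge2\Delta/\kappa$.

We have $\theta(y+\alpha s)\le\theta(y)+\alpha\langle F(y),s\rangle+\alpha^2\|s\|^2$ and $-\langle F(y),s\rangle\ge\|s\|^2/\kappa$. So the line search returns $\alpha\ge1/(3\kappa)$. Also $-\langle F(y),s\rangle\ge\|F(y)\|^2/2\ge\Delta/\kappa$. Every iteration therefore multiplies $\Delta$ by at most $1-1/(12\kappa^2)$. Take $\Gamma=8\kappa^2\chi$. Then each window contains the value $\delta$ of at most $O(\kappa^2\log\Gamma)$ iterates.

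Next we show that
\begin{equation}\label{eq:homog}
|2\Delta-\langle F(y),e\rangle|\le\chi\rho(\delta)\delta .
\end{equation}
For $\|H\|\le\delta$, let $u(t)=\Theta(Z^*+tH)-\Theta(Z^*)-t\langle G(Z^*),H\rangle$. For almost every $H$, the derivative $G'(Z^*+tH)$ exists and is a Newton operator for almost every $t$. For such $H$, \eqref{eq:uniform} gives
\[
|2u(1)-u'(1)|=\Big|\int_0^1\big(u'(t)-tu''(t)\big)\,dt\Big|\le\chi\rho(\delta)\delta .
\]
By continuity, the bound on $|2u(1)-u'(1)|$ holds for all $\|H\|\le\delta$. The choice $H=\cA e$ gives \eqref{eq:homog}, because the terms involving $\cD$ cancel.

Now let $\delta$ be regular, and put $r=\kappa\chi\rho(\delta)\le\delta/(32\kappa)$. By \eqref{eq:uniform}, $\|y+s-y^*\|\le r$. Hence $\theta(y+s)-\theta(y)\le r^2-\Delta$. By \eqref{eq:homog} and $\|F(y)\|\le2\delta$,
\[
\langle F(y),s\rangle\ge-\langle F(y),e\rangle-2\delta r\ge-2\Delta-3\delta r .
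\]
Since $r^2+\frac34\delta r\le\delta^2/(4\kappa)=\Delta/2$, the step $\alpha=1$ is accepted. The next value of $\delta$ is then at most $\sqrt{2\kappa}\,r\le2\Gamma\rho(\delta)$. Lemma \ref{lem:count}, with $\sqrt{2\kappa}\,R$ in place of $R$, completes the proof.
\end{proof}

\subsection{A safeguarded method in the arithmetic model}

To obtain a polynomial algorithm, we must replace the factor $\kappa^2$ by a power of $\log\kappa$. We must also avoid exact eigenvalue decompositions. We use two known algorithms.
\begin{itemize}
\item Renegar \cite{Renegar87}: if all roots of a polynomial of degree $n$ have modulus at most $\varrho$, then they can be approximated within $\zeta\le\varrho$ by a number of arithmetic operations polynomial in $n$ and $\log\log(4\varrho/\zeta)$.
\item Yamnitsky and Levin \cite{YL82}: given a simplex in $\R^d$ and a halfspace whose boundary contains its centroid, $O(d^2)$ arithmetic operations produce a simplex that contains their intersection. Its volume is at most $\exp(-c_0/d^2)$ times the original volume, where $c_0>0$ is an absolute constant.
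\end{itemize}

\begin{lemma}\label{lem:eig}
Let $\|Z\|\le\varrho$ and $0<\eta\le\varrho$. With a number of arithmetic operations polynomial in $n$ and $\log\log(4\varrho/\eta)$, one can compute an exactly orthogonal $U$ and a nonincreasing $z$ such that $\|Z-U\Diag(z)U^\T\|\le\eta$.
\end{lemma}
\begin{proof}
Let $0<\zeta\le\varrho$. Apply Renegar's algorithm to the characteristic polynomial to find a real $\mu$ within $\zeta$ of an eigenvalue. If $Z-\mu I$ is singular, let $u$ be a null vector. Otherwise let $u$ be a longest column of $(Z-\mu I)^{-1}$. In both cases, $\|(Z-\mu I)u\|\le\sqrt n\,\zeta\|u\|$. Scale $u$ so that $u_j=\|u\|_\infty=1$ for some $j$.

Heron's iteration finds $s\in[\|u\|,\|u\|+\zeta/\varrho]$ in $O(\log n+\log\log(4\varrho/\zeta))$ steps. Put $w=u+se_j$ and $Q=I-2ww^\T/\|w\|^2$. This matrix is exactly orthogonal. For $s=\|u\|$ it would send $e_j$ to $-u/\|u\|$, and since $\|w\|\ge2$, the actual image differs from this by $O(\zeta/\varrho)$. Hence $\|(QZQ-\mu I)e_j\|=O(\sqrt n\,\zeta)$.

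Replace row and column $j$ of $QZQ$ by $\mu e_j$. Repeat the procedure on the complementary principal submatrix, whose norm is at most $\varrho$. The total error is $O(n^{3/2}\zeta)$. Take $\zeta$ to be a small constant multiple of $\eta/n^2$, and sort the resulting diagonal.
\end{proof}

Let \eqref{eq:F} be $(\kappa,R)$-conditioned and let $0<\eps\le R$. Fix
\[
\eta=\frac{\eps}{64d\kappa^2}.
\]
At a point $y$ with $\|y-y^*\|\le3R$, the matrix $Z=\cA y+Z_0$ has norm at most $5R$. Lemma \ref{lem:eig} gives a matrix $\widetilde Z$ with a known eigenvalue decomposition and $\|\widetilde Z-Z\|\le\eta$. We can therefore compute
\[
\widetilde F(y)=\cD y+\cB G(\widetilde Z)+c,\qquad M(y)=\cD+\cB V\cA,
\]
where $V$ is a Newton operator at $\widetilde Z$. Note that $\|\widetilde F(y)-F(y)\|\le\eta$.

\begin{lemma}\label{lem:cut}
Given $y_0$ and $\delta\in[\eps,R]$ with $\|y_0-y^*\|\le\delta$, one can find $y$ with $\|y-y^*\|\le\delta/2$ by $O(d^3\log(d\kappa))$ simplex cuts. Each cut needs at most one evaluation of $\widetilde F$.
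\end{lemma}
\begin{proof}
Start with the simplex with vertices $v=y_0-2\delta\mathbf 1$ and $v+4d\delta e_i$, $i=1,\dots,d$. It contains the ball of radius $2\delta$ about $y_0$, and its volume is at most $(12\delta)^d$. At the current centroid $y$, proceed as follows.
\begin{itemize}
\item If $\|y-y_0\|>2\delta$, put $a=y-y_0$.
\item Otherwise put $a=\widetilde F(y)$, and stop if $\|a\|\le\delta/(4\kappa)$.
\end{itemize}
Unless we have stopped, cut with the halfspace $\{x:\langle a,x-y\rangle\le0\}$. If we stop, (A1) gives $\|y-y^*\|\le\kappa\|F(y)\|\le\delta/2$.

We claim that every cut retains the ball of radius $r=\delta/(64\kappa^2)$ about $y^*$. This is clear for cuts of the first kind. For a cut of the second kind, put $t=\|y-y^*\|$. Then $t\ge\|F(y)\|/2\ge\delta/(16\kappa)$, so $\eta\le r\le t/(4\kappa)$. For $x$ in the ball, (A1) gives
\[
\langle a,y-x\rangle\ge t^2/\kappa-\eta t-(2t+\eta)r\ge0 .
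\]
This proves the claim. A comparison of volumes bounds the number of cuts.
\end{proof}

\medskip\noindent{\bf Algorithm N.} Start with $y=0$ and $\delta=R$. While $\delta>\eps$, do the following.
\begin{itemize}
\item[1.] If $M(y)$ is invertible, put $y^+=y-M(y)^{-1}\widetilde F(y)$. If moreover $\|y^+-y\|\le2\delta$, put $\delta^+=\kappa(\|\widetilde F(y^+)\|_1+\eta)$.
\item[2.] If $\delta^+$ was defined in Step 1 and $\delta^+\le\max\{\delta/2,\eps\}$, replace $(y,\delta)$ by $(y^+,\delta^+)$. Otherwise replace $y$ by the point from Lemma \ref{lem:cut}, and halve $\delta$.
\end{itemize}

\begin{proposition}\label{prop:N}
Algorithm N returns $y$ with $\|y-y^*\|\le\eps$ after
\[
O\big(n\log\log(4R/\eps)+n\log(d\kappa\chi)\big)
\]
iterations. It calls Lemma \ref{lem:cut} only $O(n\log(d\kappa\chi))$ times. The total number of arithmetic operations is polynomial in $n$, $d$, $\log\beta$, $\log\kappa$ and $\log\log(4R/\eps)$.
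\end{proposition}
\begin{proof}
The inequality $\|y-y^*\|\le\delta\le R$ holds throughout. Indeed, if $\delta^+$ is defined, then $\|y^+-y^*\|\le3R$, and (A1) gives $\|y^+-y^*\|\le\kappa\|F(y^+)\|\le\delta^+$.

Take $\Gamma=8d\kappa^2\chi$. Every iteration except possibly the last reduces $\delta$ by a factor of at least $2$. So only $O(n\log\Gamma)$ iterations start with $\delta$ in a window or with $\delta>R/(2\kappa)$.

Consider any other iteration. We have $\|\widetilde Z-Z^*\|\le\delta+\eta\le2\delta\le R/\kappa$, so (A2) applies. With $Z=\cA y+Z_0$,
\[
y^+-y^*=-M(y)^{-1}\cB\big[G(\widetilde Z)-G(Z^*)-V(\widetilde Z-Z^*)+V(\widetilde Z-Z)\big].
\]
By \eqref{eq:uniform}, $\|y^+-y^*\|\le\kappa(4\chi\rho(\delta)+\eta)\le\delta$. Hence $\delta^+$ is defined, and
\[
\delta^+\le\kappa\big(2d\|y^+-y^*\|+d\eta+\eta\big)\le\Gamma\rho(\delta)+\eps/2\le\max\{2\Gamma\rho(\delta),\eps\}.
\]
Since $2\Gamma\rho(\delta)\le\delta/2$, the Newton step is accepted. Lemma \ref{lem:count}, applied to the iterations with $\delta\le R/(2\kappa)$, bounds the number of these steps. The operation count follows from Lemmas \ref{lem:eig} and \ref{lem:cut} and Gaussian elimination.
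\end{proof}

We now obtain the main result.

\begin{theorem}\label{thm:main}
Let $f$ be admissible of size $\beta$, let $\cM$ satisfy \eqref{eq:K}, and let $C\in\S^n$ and $0<\eps\le1$. A deterministic algorithm computes $X\in\mathrm{dom}(f\circ\lambda)$ within distance $\eps$ of the solution $X^*$ of \eqref{eq:GE}. The number of arithmetic operations is polynomial in
\[
n,\qquad\log\beta,\qquad\log K,\qquad\tau:=\log\log\frac{4+\|C\|}{\eps}.
\]
The number of Newton steps is $O(n\tau+n\log K+n^2\log(n\beta))$.
\end{theorem}
\begin{proof}
Apply Algorithm N, with accuracy $\eps/2$, to the equation of Proposition \ref{prop:PR}. At the final point, return $X=\frac12(\widetilde Z+G(\widetilde Z))=P_{f\circ\lambda}(\widetilde Z)$. Then $\|X-X^*\|\le\|\widetilde Z-Z^*\|\le\eps$. The bounds follow from Proposition \ref{prop:N}, because $d=n^2$ and $\log\log(8R/\eps)=O(\tau+\log(nK\beta))$.
\end{proof}

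\section{Exact complexity}\label{sec:exact}

A \emph{straight-line program} is a sequence of additions, subtractions and multiplications applied to the constant $1$ and, possibly, to variables. In this section the data are rational and are written in binary. The input size $L$ includes $n$ and $\log\beta$.

\begin{theorem}\label{thm:exact}
Suppose that we are given an admissible $f$, rational $\cM$ and $C$ with $\cM+\cM^*$ positive definite, and a polynomial $p$ in the entries of $X$ presented by a straight-line program. The sign of $p(X^*)$ can be determined with a number of arithmetic operations polynomial in $L$. It can also be determined in polynomial time by a Turing machine with a $\PosSLP$ oracle.
\end{theorem}
\begin{proof}
A positive definite rational matrix has all its eigenvalues between $2^{-\mathrm{poly}(L)}$ and $2^{\mathrm{poly}(L)}$. So \eqref{eq:K} holds with an explicit $K=2^{\mathrm{poly}(L)}$.

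Fix a cell $P$ that contains $\lambda(Z^*)$, and let $\ell$ be the affine piece of $g$ on $P$. The number $t^*=p(X^*)$ is the only real $t$ for which there exist $Z,U,z,Y,X$ with
\begin{gather*}
U^\T U=I,\quad z\in P,\quad Z=U\Diag(z)U^\T,\quad Y=U\Diag(\ell(z))U^\T,\\
2X=Z+Y,\quad 2\cM X+2C+Z-Y=0,\quad t=p(X).
\end{gather*}
Introduce one variable for each instruction of $p$, and clear denominators. We obtain an existential formula with $\mathrm{poly}(L)$ variables and at most $2^{\mathrm{poly}(L)}$ polynomials. These have degree at most three and integer coefficients of $\mathrm{poly}(L)$ bits.

By quantifier elimination \cite[Theorem 14.16]{BPR06}, the set $\{t^*\}$ is described by sign conditions on univariate integer polynomials whose degrees and coefficient bit lengths are at most $2^{\mathrm{poly}(L)}$. Since this set is a single point, $t^*$ is a root of a nonzero polynomial among them. By Cauchy's bound, either $t^*=0$ or $|t^*|\ge\omega:=2^{-2^{q(L)}}$, where $q$ is a fixed polynomial. After enlarging $q$, we may also assume that $p$ is $1/\omega$-Lipschitz on the unit ball about $X^*$.

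Compute $\omega$ by repeated squaring, and apply Theorem \ref{thm:main} with $\eps=\omega^2/3$. This takes $\mathrm{poly}(L)$ arithmetic operations and gives $|p(X)-t^*|\le\omega/3$. Comparing $p(X)$ with $\pm\omega/2$ determines the sign of $t^*$.

For the last assertion, represent each intermediate rational number by straight-line programs for its numerator and denominator, as in \cite{ABKM09}. Each comparison then becomes a bounded number of $\PosSLP$ queries.
\end{proof}

The coefficients of the characteristic polynomial have straight-line programs of polynomial length. Theorem \ref{thm:exact} therefore computes the rank of $X^*$. For the PSD cone, it also compares the optimal value with a rational number. It decides strict complementarity as well, since this is the condition $\det(X^*+\cM X^*+C)\ne0$.

We next show that the oracle is necessary, even for well-conditioned problems. Let
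\[
Z(t)=\begin{pmatrix}t&1\\1&0\end{pmatrix},\qquad s=\sqrt{t^2+4}.
\]
Then $|Z(t)|=(Z(t)^2+I)/s$, and hence
\begin{equation}\label{eq:phi}
\Pi(Z(t))_{11}=\frac12+\frac t2+\varphi(t),\qquad\varphi(t)=\frac{t^2}4\Big(\frac1s+\frac1{s+2}\Big).
\end{equation}
Since $2\le s\le2+t^2/4$, we have $\varphi(t)\ge0$ and $0\le\frac3{16}t^2-\varphi(t)\le\frac1{32}t^4$. Below, $\varphi$ and squaring act on vectors componentwise.

\begin{lemma}\label{lem:encode}
Let $S\in\S^N$ and $b\in\R^N$ be rational, with $\|S\|_2\le1/2$. In polynomial time one can construct a semidefinite least squares problem on $\S^{2N}$ with the following properties. The operator $\cM$ is self-adjoint with spectrum in $[1/3,5/3]$. If $t=S\varphi(t)+b$, then the minimizer is the block diagonal matrix with blocks $\Pi(Z(t_1)),\dots,\Pi(Z(t_N))$.
\end{lemma}
\begin{proof}
Let $B=-S(I+S/2)^{-1}$. Then $B$ is symmetric, $\|B\|_2\le2/3$, and $I+B/2=(I+S/2)^{-1}$. Let $E_i$ be the matrix unit in position $(2i-1,2i-1)$. Put
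\[
c=-\tfrac12B\mathbf 1-(I+B/2)b,\qquad \cM X=X+\sum_{i,j}B_{ij}\langle E_j,X\rangle E_i,\qquad C=\sum_ic_iE_i-\bigoplus_iZ(0).
\]
Multiplying $t=S\varphi(t)+b$ by $I+B/2$ gives $t=-B(\frac12\mathbf 1+\frac12t+\varphi(t))-c$. By \eqref{eq:phi}, the matrix $X=\bigoplus_i\Pi(Z(t_i))$ therefore satisfies $X-\cM X-C=\bigoplus_iZ(t_i)$. Thus $X=\Pi(X-\cM X-C)$, which is the optimality condition.
\end{proof}

The symmetry of $S$ forces each gate of a simulated circuit to act on its inputs as well as on its outputs. We make this feedback negligible by letting the signals decay doubly exponentially.

\begin{theorem}\label{thm:hard}
$\PosSLP$ reduces, by a polynomial-time many-one reduction, to deciding whether a specified diagonal entry of
\[
\mathrm{argmin}\{\tfrac12\langle X,\cM X\rangle+\langle C,X\rangle: X\succeq0\}
\]
exceeds $1/2$. This holds even if the spectrum of $\cM$ lies in $[1/3,5/3]$. Consequently, exact semidefinite least squares and $\PosSLP$ are equivalent under polynomial-time Turing reductions.
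\end{theorem}
\begin{proof}
Let $a_0=1,a_1,\dots,a_m$ be the values of a straight-line program, with $m\ge1$. Replacing its output $a$ by $2a-1$, we may assume that $a_m\ne0$.

(a) \emph{A layered circuit of squares.} Put $T=2m+5$. Each of the layers $0,\dots,T$ has one gate, with value $2$. For $0\le j\le m$, layer $T+j$ has gates $(k,l)$, $0\le k\le l\le j$, with values $a_k+a_l$. Let $x^{(j)}$ be the vector of values in layer $j$. Its entries are at most $\Lambda=2^{2^{m+1}}$ in absolute value.

Each of $a_0,\dots,a_{j+1}$ is a signed sum of at most two products $a_ka_l$ with $k,l\le j$, because $a_0=1$. Moreover,
\[
a_ka_l=\tfrac12(a_k+a_l)^2-\tfrac18(2a_k)^2-\tfrac18(2a_l)^2 .
\]
Hence $x^{(j+1)}=W_j(x^{(j)})^2$ for explicit rational matrices $W_j$ whose rows have $\ell_1$ norm at most $3$. For $j<T$ we take $W_j=1/2$.

Let $N$ be the number of gates, and assemble the blocks $W_j$ into a matrix $W\in\R^{N\times N}$. Put
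\[
S=\frac{W+W^\T}{12N},\qquad\theta=\frac1{64N}.
\]
Let $b$ equal $\theta/2$ in layer $0$ and vanish elsewhere. The rows of $S$ have $\ell_1$ norm at most $1/2$, so Lemma \ref{lem:encode} applies.

(b) \emph{A rapidly decaying solution.} Let $t^{(j)}$ be the part of $t$ in layer $j$, and let $\tau_j=\|t^{(j)}\|_\infty$. Put $\tau_j=0$ beyond the last layer. The mapping $t\mapsto S\varphi(t)+b$ sends the box $\{t:\tau_j\le\theta^{2^j}\text{ for all }j\}$ into itself. By Brouwer's theorem, it has a fixed point $t$ in this box.

This point satisfies $\tau_{j+1}\le\frac12\max\{\tau_j^2,\tau_{j+2}^2\}$. If $\tau_{j+2}\le\tau_{j+1}^2$, then $\tau_{j+2}^2\le\tau_{j+1}$, and it follows that $\tau_{j+1}\le\tau_j^2$. By downward induction, $\tau_{j+1}\le\tau_j^2$ for all $j$. The feedback from layer $j+2$ to layer $j+1$ is therefore at most $\tau_j^8/2$. Together with the bounds on $\varphi$, this gives
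\begin{equation}\label{eq:gate}
\|t^{(j+1)}-\theta W_j(t^{(j)})^2\|_\infty\le\tau_j^4 .
\end{equation}
We have $t^{(0)}\ge\theta/2$, because $\varphi\ge0$ and $W_0>0$. Since $\tau_j^2<\theta/2$, \eqref{eq:gate} shows inductively that $t^{(j)}>0$ for all $j\le T$.

(c) \emph{Reading the output.} Put $\sigma_T=t^{(T)}/2>0$ and $\sigma_{j+1}=\theta\sigma_j^2$. For $j\ge T$, let $e_j=\|t^{(j)}/\sigma_j-x^{(j)}\|_\infty$. Then $e_T=0$ and $\sigma_j^2/\theta\le2^{-2^T}$. As long as $e_j\le1$, dividing \eqref{eq:gate} by $\sigma_{j+1}$ gives
\[
e_{j+1}\le9\Lambda e_j+16\Lambda^42^{-2^T}.
\]
By induction, $e_{T+j}\le(10\Lambda)^j\,16\Lambda^42^{-2^T}$ for $0\le j\le m$. This bound is less than $1$, because $\log\big((10\Lambda)^m16\Lambda^4\big)\le2^{2m+4}<2^T$.

The gate $(m,m)$ of the last layer has value $2a_m$, and $|2a_m|\ge2$. So the corresponding coordinate $t_i$ has the sign of $a_m$. By \eqref{eq:phi}, $\Pi(Z(t_i))_{11}-\frac12$ has the same sign. Lemma \ref{lem:encode} completes the reduction. The reduction in the opposite direction is Theorem \ref{thm:exact}.
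\end{proof}

\section{Extensions}\label{sec:ext}

\subsection{The nearest correlation matrix}

Consider the problem
\begin{equation}\label{eq:ncm}
\min\{\tfrac12\|X-C\|^2:\ \diag(X)=\mathbf 1,\ X\succeq0\}.
\end{equation}
Its solution is $X^*=\Pi(C+\Diag(y^*))$, where $y^*$ is a zero of $F(y)=\diag\,\Pi(C+\Diag(y))-\mathbf 1$ \cite{Malick04,QiSun06}. This equation has the form \eqref{eq:F} with $\cD=0$ and $g(z)=z^+$, the componentwise positive part.

\begin{theorem}\label{thm:ncm}
The solution of \eqref{eq:ncm} can be approximated within $\eps\in(0,1]$ by a number of arithmetic operations polynomial in $n$, $\log(2+\|C\|)$ and $\log\log(4/\eps)$. For rational $C$, the conclusions of Theorem \ref{thm:exact} hold.
\end{theorem}
\begin{proof}
Put $R=n(n+\|C\|_1)$. We show that the equation is $(10R,R)$-conditioned. Taking the diagonal of $X^*Z^*=(X^*)^2$ gives $y^*=\diag(X^*(X^*-C))$. Since $\|X^*\|\le n$, we have $\|y^*\|\le R$. All matrices $Z$ that occur in (A1) and (A2) have norm at most $5R$. For distinct $a,b\in[-5R,5R]$,
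\begin{equation}\label{eq:dd}
\frac{a^+-b^+}{a-b}\ge\frac{a^++b^+}{10R}.
\end{equation}

Let $h=y-y^*$ and $H=\Diag(h)$. By \eqref{eq:HW} and \eqref{eq:dd},
\[
\langle F(y),h\rangle=\langle\Pi(Z^*+H)-\Pi(Z^*),H\rangle\ge\frac{\langle X^*,H^2\rangle}{10R}=\frac{\|h\|^2}{10R}.
\]
This is (A1).

For (A2), let $\|Z-Z^*\|\le1/10$. Then every diagonal entry of $\Pi(Z)$ is at least $1/2$. A Newton operator $V$ at $Z$ multiplies $\widetilde H_{ij}$ by a number that is at least $(z_i^++z_j^+)/(10R)$. This follows from \eqref{eq:dd} if $z_i\ne z_j$, and is clear otherwise. Hence, for every $H=\Diag(h)$,
\[
\langle H,VH\rangle\ge\frac{\langle\Pi(Z),H^2\rangle}{5R}\ge\frac{\|h\|^2}{10R}.
\]
This gives (A2). Now apply Proposition \ref{prop:N} and return $\Pi(\widetilde Z)$. The proof of Theorem \ref{thm:exact} applies with the optimality conditions of \eqref{eq:ncm} in place of those of \eqref{eq:GE}.
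\end{proof}

\subsection{Products of cones and rectangular matrices}

A problem over a product of PSD cones is a special case of \eqref{eq:GE}. Place the blocks on the diagonal of one matrix. Extend $\cM$ by the identity and $C$ by zero on the remaining entries. The block diagonal solution of the original problem then solves the larger one.

Next, let $q$ be a strongly convex quadratic on $\R^{n_1\times n_2}$, and consider the minimization of $q$ plus the Ky Fan $k$-norm. The cases $k=1$ and $k=\min\{n_1,n_2\}$ give the spectral and nuclear norms. Let $f(z)$ be half the sum of the $2k$ largest numbers $|z_i|$, and minimize
\[
q(X_{12})+\tfrac12\|X_{11}\|^2+\tfrac12\|X_{22}\|^2+f(\lambda(X))
\]
over block matrices $X\in\S^{n_1+n_2}$. This objective is invariant under $X\mapsto-DXD$, where $D=\Diag(I,-I)$. Its unique minimizer therefore has $X_{11}=0$ and $X_{22}=0$. For such $X$, the value $f(\lambda(X))$ is the Ky Fan $k$-norm of $X_{12}$. So Theorems \ref{thm:main} and \ref{thm:exact} apply to these problems as well.

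\section{Conclusions}\label{sec:conc}

The semismoothness of polyhedral spectral operators is uniform away from at most $n+1$ scales. This turns the local theory of the semismooth Newton method into a global complexity theory. It gives a doubly logarithmic algorithm for strongly convex MOPs, and it identifies the exact complexity of semidefinite least squares with that of $\PosSLP$.

Two limitations remain. First, we have not optimized the polynomials in our bounds. They improve on interior-point bounds only at very high accuracy. Second, the algorithm depends on the logarithm of the condition number. A general SDP can be regularized into the form \eqref{eq:mop}, but the regularization parameter may have to be doubly exponentially small, and then $\log K$ is exponential. Nor can arbitrary linear constraints be absorbed into the nonsmooth term, since the projection onto a slice of the PSD cone can fail to be semismooth of any prescribed positive order \cite{CMS25}. It is open whether $\log K$ in Theorem \ref{thm:main} can be replaced by $\log\log K$.

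\end{document}
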